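# Sharp packing estimates for rectifiable curves, and a traveling salesman theorem in every metric space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Badger and McCurdy proved that the windows in which a rectifiable curve in a Banach space resembles two or more segments are summable against the weight $\beta^q$ for every $q>0$. We determine exactly which nondecreasing weights are admissible. The proof replaces their martingale argument by a packing lemma valid in every metric space. The same lemma gives a weak-type endpoint estimate for metric beta numbers, which proves a conjecture of David and Schul. We then characterize subsets of rectifiable curves in every metric space by a multiscale sum of triangle defects. In $L_p$, $1<p<\infty$, the characterization reduces to a single Menger-curvature sum.

## 1. Known and new results

Put $r_k=2^{-k}$. Balls are closed, and a set is *$r$-separated* if its distinct points are at distance at least $r$. A *ball family* for a metric space $E$, with inflation factor $A>1$, is
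$$\mathscr G=\{B(x,Ar_k):x\in X_k,\ k\in\mathbb Z\},$$
where each $X_k\subset E$ is $r_k$-separated. It is a *multiresolution family* if the $X_k$ are maximal and $X_k\subset X_{k+1}$. The ball $Q$ indexed by $(x,k)$ has centre $x_Q=x$, generation $k$ and scale $r_Q=r_k$. The *mass* of a subfamily is
$$\|\mathscr F\|=\sum_{Q\in\mathscr F}r_Q .$$
A *rectifiable curve* is a compact connected metric space $\Gamma$ with $0<\mathcal H^1(\Gamma)<\infty$.

### 1.1. Almost flat arcs

In a real Banach space, Jones's beta number is
$$\beta_E(Q)=\inf_{\text{lines }\ell}\ \sup_{y\in E\cap Q}\frac{d(y,\ell)}{\operatorname{diam}Q}.$$

We recall the setting of [BM2]. Let $\Gamma$ be a rectifiable curve in a Banach space, $f:[0,1]\to\Gamma$ any continuous surjection, and $\mathscr G$ a ball family for $\Gamma$. For $\lambda\in\{1,5\}$, let $\Lambda(\lambda Q)$ be the set of arcs $f|_I$ such that $I$ is a component of $f^{-1}(2\lambda Q)$ and $f(I)$ meets $\lambda Q$. We identify arcs, and sets of arcs, with their images. Put
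$$b_\lambda(Q)=\beta_{\Lambda(\lambda Q)}(2\lambda Q),\qquad S^*(\lambda Q)=\{\tau\in\Lambda(\lambda Q):\beta_\tau(\tau)\le 50\epsilon_2b_\lambda(Q)\}.$$
Note that $\beta_\Gamma(Q)\le10\,b_\lambda(Q)$. The family $\mathscr B^\lambda$ consists of the $Q\in\mathscr G$ such that:

- (i) $\beta_\Gamma(Q)\neq0$ and $\Gamma\not\subset14Q$;
- (ii) every $\tau\in\Lambda(\lambda Q)$ meeting $B(x_Q,r_Q/3)$ has $\beta_\tau(\tau)\le\epsilon_2\beta_\Gamma(Q)$;
- (iii) $\beta_{S^*(\lambda Q)}(2\lambda Q)>\epsilon_1b_\lambda(Q)$.

Let $\mathscr B=\mathscr B^1\cup\mathscr B^5$. The Main Theorem of [BM2] states that, for $\epsilon_2=2^{-55}\epsilon_1/A$ and every $q>0$,
$$\sum_{Q\in\mathscr B}\beta_\Gamma(Q)^q\,r_Q\le C(q,A,\epsilon_1)\,\mathcal H^1(\Gamma).$$
Its proof bounds the mass of the level set $\{b_\lambda\approx t\}$ by $C\log(2/t)\,\mathcal H^1(\Gamma)$. We remove the logarithm, and this gives the optimal statement.

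**Theorem 1.** *Let $0<\epsilon_1<1$ and $0<\epsilon_2\le10^{-5}\epsilon_1$. There is $C=C(A,\epsilon_1)$ such that, for $\lambda\in\{1,5\}$ and every $t>0$,*
$$\big\|\{Q\in\mathscr B^\lambda:t\le b_\lambda(Q)<2t\}\big\|\le C\,\mathcal H^1(\Gamma).\tag{1.1}$$
*For every nondecreasing $\phi:[0,1]\to[0,\infty)$,*
$$\sum_{Q\in\mathscr B}\phi(\beta_\Gamma(Q))\,r_Q\le C\,\mathcal H^1(\Gamma)\sum_{j\ge0}\phi(2^{-j}).\tag{1.2}$$
*If $\sum_j\phi(2^{-j})=\infty$, the left side of (1.2) is not bounded by any fixed multiple of $\mathcal H^1(\Gamma)$, even for rectangles in the Euclidean plane.*

### 1.2. Metric beta numbers

Put $\partial_1(a,b,c)=d(a,b)+d(b,c)-d(a,c)$. The *defect* $\partial(T)$ of a triple $T$ is the minimum of $\partial_1$ over its orderings. It is attained when $ac$ is a longest side. With $\sup\emptyset=0$, define
$$\delta_E(Q)=\sup_{T\subset E\cap Q}\frac{\partial(T)}{r_Q},\qquad \kappa_E(Q)=\sup_{\substack{T\subset E\cap Q\\ T\ r_Q\text{-separated}}}\frac{\partial(T)}{r_Q}.$$
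Then $\kappa_E\le\delta_E\le2A$. In the notation of [DS], $\delta_E=A(\beta^E_\infty)^2$. The number $\kappa_E(Q)$ is comparable to $r_Q^2$ times the largest squared Menger curvature of a separated triple in $E\cap Q$.

David and Schul [DS, Theorem A] proved $\sum\delta_\Gamma(Q)^qr_Q\lesssim\mathcal H^1(\Gamma)$ for $q>1$ when $\Gamma$ is doubling. They conjectured that doubling is unnecessary [DS, Remark 1.6]. The estimate fails for $q=1$ in the plane with the $\ell_1$ norm [S3, Example 3.3.1]. We prove the conjecture together with a weak-type endpoint.

**Theorem 2.** *For every rectifiable curve $\Gamma$, every ball family for it, and every $t>0$,*
$$\|\{Q:\delta_\Gamma(Q)>t\}\|\le C(A)\,\mathcal H^1(\Gamma)/t .$$
*Consequently $\sum_Q\delta_\Gamma(Q)^qr_Q\le C(A,q)\,\mathcal H^1(\Gamma)$ for every $q>1$.*

### 1.3. The analyst's traveling salesman problem

Let $E$ be a bounded set, with at least two points, in a Banach space. Let $\mathcal L(E)\in(0,\infty]$ be the infimum of $\mathcal H^1(\Gamma)$ over rectifiable curves $\Gamma\supset E$ in that space. Every metric space embeds isometrically in a Banach space, so $E$ may be any bounded metric space.

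In Hilbert space, $\mathcal L(E)\approx\operatorname{diam}E+\sum\beta_E(Q)^2r_Q$. This is due to Jones [J], Okikiolu [O] and Schul [S1], with corrections in [BM1, BM2, K]. In $\ell_p$, $p\ne2$, the sharp sufficient and necessary exponents of $\beta_E$ differ [BM1, BM2]. The introduction of [BM2] records that no characterization was known in an infinite-dimensional non-Hilbert Banach space.

In metric spaces, Hahlomaa [H] proved that finiteness of a Menger-curvature sum is sufficient. Schul's $\ell_1$ example shows that the converse estimate fails, and he pointed out that the triples could be restricted further [S3]. A characterization is known for Ahlfors-regular sets [S2]. To my knowledge, these are the best previous results.

We use the following restriction on triples. The *lens* of $a\neq b$ is
$$\{z:\max(d(z,a),d(z,b))<d(a,b)\}.$$
Two points of $X_k$ are *adjacent* if their lens contains no point of $X_k$; this is Toussaint's relative neighbourhood graph [T]. The *cell* of an adjacent pair consists of the pair and the points of $X_{k+1}$ in its lens. For $Q$ of generation $k+1$, put
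$$\nu(Q)=r_Q^{-1}\sup\partial(T),$$
where $T$ ranges over the triples in $Q$ that lie in the cell of some adjacent pair $a,b\in X_k\cap Q$. Thus $\nu(Q)\le\kappa_E(Q)$, and $\nu(Q)$ depends only on two consecutive nets inside $3Q$.

**Theorem 3.** *Let $A\ge140$ and $q>1$. For every such $E$ and every multiresolution family for $E$,*
$$\mathcal L(E)\approx\operatorname{diam}E+\sum_Q\big(\nu(Q)+\kappa_E(Q)^q\big)r_Q ,$$
*with constants depending only on $A$ and $q$.*

In $L_p$ no restriction on the separated triples is needed. If the norm is smooth, let $J_u$ denote the norm-one functional with $J_u(u)=|u|$, for $u\ne0$.

**Theorem 4.** *Suppose the norm is smooth and, for some $\Theta\ge1$,*
$$1-J_u(v)\le\Theta\,(1-J_v(u))\qquad\text{whenever }|u|=|v|=1.\tag{1.3}$$
*Then, for every multiresolution family with $A\ge140$,*
$$\mathcal L(E)\approx\operatorname{diam}E+\sum_Q\kappa_E(Q)\,r_Q ,$$
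*with constants depending only on $A$ and $\Theta$. Every real $L_p(\mu)$, $1<p<\infty$, satisfies (1.3) with $\Theta=\Theta(p)$.*

The proofs do not use the theorems quoted above. Beyond textbook facts, we need only Ważewski's theorem (see [AO, Theorem 4.4]): *a rectifiable curve $\Gamma$ is the image of a continuous map $g:[0,1]\to\Gamma$ of length at most $2\mathcal H^1(\Gamma)$.* Telescoping the lengths of inscribed polygons is an idea from [O, S1]. The construction in §5.1 follows the general scheme of [J, H].

## 2. Forks and charts

Fix a rectifiable curve $\Gamma$, put $L=\mathcal H^1(\Gamma)$, and fix $g$ as above. In this section balls are taken in $\Gamma$. Unless stated otherwise, we keep only the generations with $r_k\le\operatorname{diam}\Gamma$, so that $\sum_kr_k\le2L$.

A distance function maps connected sets onto intervals. This gives two facts:

- A countable cover of a connected set $K$ has total diameter at least $\operatorname{diam}K$.
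- A countable cover of $B(x,\rho)$, where $\rho\le\frac12\operatorname{diam}\Gamma$, has total diameter at least $\rho$.

The balls $B(x,r_k/3)$, $x\in X_k$, are disjoint, so
$$r_k\,\#X_k\le3L.\tag{2.1}$$

**Definition.** A *$\rho$-fork* is a pair $(K,y)$, with $K\subset\Gamma$ nonempty and connected and $y\in\Gamma$, such that
$$\rho\le d(y,z)\le\operatorname{diam}K-\rho\qquad\text{for all }z\in K.$$
A $\rho$-fork is also a $\rho'$-fork for $0<\rho'<\rho$.

**Lemma 5.** *Let $N\ge1$. In any ball family for $\Gamma$, the balls $Q$ such that $B(x_Q,Nr_Q)$ contains an $(r_Q/N)$-fork have mass at most $C(N)L$.*

*Proof.* Let $H(s)$ be the infimum of $\sum\operatorname{diam}U_i$ over countable covers of $\Gamma$ by sets of diameter at most $s$. Then $H$ is nonincreasing and $H\le L$. Fix an integer $m$ with $2^m\ge16N$ and put
$$\Delta_k=H(r_{k+m})-H(r_{k-m})+r_k .$$
By telescoping, $\sum_k\Delta_k\le(2m+2)L$.

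Fix $k$ and write $r=r_k$, $\rho=r/N$ and $s=r_{k+m}\le\rho/16$. Choose a cover $\{U_i\}$ admissible for $H(s)$ with total diameter at most $H(s)+r$. Put
$$\mu(S)=\sum_{U_i\cap S\neq\emptyset}\operatorname{diam}U_i .$$
Suppose $S_1,\dots,S_n$ have diameters at most $11Nr$ and mutual distances greater than $s$. For each $j$, merge the $U_i$ that meet $S_j$ into one set. The resulting cover is admissible for $H(r_{k-m})$, so
$$\sum_j\big(\mu(S_j)-\operatorname{diam}S_j-2s\big)\le\Delta_k.\tag{2.2}$$

Let $Z\subset X_k$ be the set of centres in question, and let $Z'$ be a maximal $5Nr$-separated subset of $Z$. We apply (2.2) twice.

First, for $x\in Z'$ take its fork $(K,y)$ and put $S=K\cup B(y,\rho/2)\subset B(x,2Nr)$. The fork inequalities give $\operatorname{diam}S=\operatorname{diam}K$. No $U_i$ meets both $K$ and $B(y,\rho/2)$, so $\mu(S)\ge\operatorname{diam}K+\rho/2$. Hence $\#Z'\cdot\rho/4\le\Delta_k$.

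Second, assign each $z\in Z$ to a point of $Z'$ within distance $5Nr$. For $x\in Z'$, let $S_x$ be the union of the balls $B(z,r/4)$ with $z$ assigned to $x$. These balls are at mutual distance at least $r/2$, and each has $\mu\ge r/4$. Also $\operatorname{diam}S_x+2s\le11Nr$. Hence
$$\#Z\cdot r/4\le\Delta_k+11Nr\,\#Z'\le(1+44N^2)\Delta_k .$$
Sum over $k$. ∎

**Lemma 6.** *Let $N,m\ge10$ be integers. Any ball family for $\Gamma$ splits into bad balls, of mass at most $C(N,m)L$, and good balls with the following structure.*

*Write $x=x_Q$, $r=r_Q$, $s=2^{-m}r$. There are times $t_0<\dots<t_n$, vertices $p_i=g(t_i)$, and real coordinates $\sigma_i$ with $\sigma_i-\sigma_{i-1}=d(p_{i-1},p_i)\le s$, such that:*

*(a) $\eta_Q:=\sigma_n-\sigma_0-d(p_0,p_n)\le s$, and $\sum_{Q\text{ good}}\eta_Q\le C(N,m)L$.*

*(b) Each $y\in B(x,Nr)$ is within $2s$ of a vertex $p_{i(y)}$. Moreover $\sigma_{i(x)}=0$, $\sigma_0\le-2Nr$ and $\sigma_n\ge2Nr$.*

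*(c) Within a generation, the intervals $I_Q=[t_0,t_n]$ have overlap at most $13N$.*

*Proof.* Let $V(s)$ be the infimum of the lengths of polygons inscribed in $g$, over partitions of $[0,1]$ whose intervals have images of diameter at most $s$. Then $V$ is nonincreasing and $V\le2L$.

Fix a generation and choose such a partition whose polygon has length at most $V(s)+r$. Give each vertex its arclength coordinate along the polygon. For each $x\in X_k$, choose a vertex within $s$ of $x$ and call its coordinate $\sigma(x)$. These coordinates are $r/2$-separated.

Declare $Q$ bad if $\sigma(x)$ is within $3Nr$ of either end of the coordinate range. This affects at most $12N+2$ balls per generation. For the other balls, take the run of vertices with coordinates within $3Nr$ of $\sigma(x)$, and subtract $\sigma(x)$ from their coordinates.

Order the centres by $\sigma(x)$ and group them by rank modulo $13N$. In each group the intervals $I_Q$ are disjoint, which proves (c). Fix an integer $m'$ with $2^{m'}\ge7N$. Deleting the interior vertices of all the runs in one group gives a partition admissible for $V(2^{m'}r)$. So in this generation
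$$\sum\eta_Q\le13N\big(V(2^{-m}r)-V(2^{m'}r)+r\big).$$
Summing over generations gives $\sum\eta_Q\le C(N,m)L$. We may therefore declare bad all balls with $\eta_Q>s$. This gives (a).

For a remaining ball, $K=g(I_Q)$ lies in $B(x,3Nr+2s)$ and has diameter at least $6Nr-3s$. If some $y\in B(x,Nr)$ has $d(y,K)\ge s$, then $(K,y)$ is an $s$-fork. By Lemma 5 we may declare these balls bad too. The rest satisfy (b). ∎

For a good ball, (a) gives
$$|\sigma_i-\sigma_j|-s\le d(p_i,p_j)\le|\sigma_i-\sigma_j| .$$
Define its *chart* $\pi:B(x,Nr)\to\mathbb R$ by $\pi(y)=\sigma_{i(y)}$. Then $\pi(x)=0$ and
$$\big|\,|\pi(y)-\pi(z)|-d(y,z)\,\big|\le5s.\tag{2.3}$$
These inequalities have three immediate consequences.

- **(C1)** An $r$-separated set has at most $5N$ points in $B(x,Nr)$.
- **(C2)** Every point of $[-(N-1)r,(N-1)r]$ is within $4s$ of a value of $\pi$.
- **(C3)** If $a,b,c\in B(x,Nr)$ are distinct and $r/2$-separated, then $b$ is in the lens of $a,c$ if and only if $\pi(b)$ lies between $\pi(a)$ and $\pi(c)$.

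## 3. Proof of Theorem 2

We may assume $t\le2A$. A generation with $r_k>\operatorname{diam}\Gamma$ has at most one ball, and $\delta_\Gamma(Q)>t$ forces $r_k<L/t$. These generations contribute at most $2L/t$.

Apply Lemma 6 with $m=10$ and $N=\lceil10A\rceil$. The bad balls have mass at most $CL\le 2ACL/t$. For a good ball put
$$e_Q=\sup_{a\le b\le c\text{ in }I_Q}\partial_1(g(a),g(b),g(c)),\qquad h_Q=\max_{y\in\Gamma\cap Q}d(y,g(I_Q))\le2s .$$
Then $\delta_\Gamma(Q)r_Q\le e_Q+6h_Q$. So a good ball with $\delta_\Gamma(Q)>t$ falls into one of two cases.

**Case 1: $e_Q>tr_Q/7$.** Process these balls in order of nonincreasing scale. Select $Q$ if $I_Q$ contains no previously marked time. In that event, mark three times in $I_Q$ with $\partial_1>tr_Q/7$.

Each selection lengthens the polygon inscribed at $0$, $1$ and the marked times by more than $tr_Q/7$. So the selected balls have mass at most $14L/t$.

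For every ball $Q$ of this case, $I_Q$ contains a time marked by a selected ball of scale at least $r_Q$. By Lemma 6(c), the total mass is at most $3\cdot13N\cdot2\cdot14L/t$.

**Case 2: $h_Q>tr_Q/7\ge e_Q$.** Write $h=h_Q$. Let $y_Q$ attain the maximum, and let $g(b)$ be a nearest point to it in $g(I_Q)$. Follow $g$ from $b$ in both directions until it first reaches distance $3h$ from $g(b)$, at times $a<b<c$. By Lemma 6(a),(b), this happens inside $I_Q$.

The set $K=g([a,c])$ has diameter at least $6h-e_Q\ge5h$, and $h\le d(y_Q,z)\le4h$ for $z\in K$. Thus $(K,y_Q)$ is an $h$-fork in $B(y_Q,4h)$.

Let $Y_j$ be a maximal $r_j$-separated subset of $\{y_Q:r_j\le h_Q<2r_j\}$. Lemma 5 gives $\sum_jr_j\#Y_j\le CL$. Assign each $Q$ with $r_j\le h_Q<2r_j$ to a pair $(y,j)$ with $y\in Y_j$ and $d(y,y_Q)<r_j$.

The balls assigned to $(y,j)$ satisfy $r_Q<14r_j/t$ and $d(x_Q,y)\le(A+1)r_Q$. By (C1) there are at most $5N$ of them per generation, so their mass is at most $140Nr_j/t$. Summing over $(y,j)$ proves the weak-type estimate.

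For the last assertion, integrate against $qt^{q-1}\,dt$ over $(0,2A)$. ∎

## 4. Proof of Theorem 1

The map $f$ need not have finite length. We first show that it nevertheless crosses most balls.

**Lemma 7.** *Let $f:[0,1]\to\Gamma$ be a continuous surjection, $D\ge1$ and $0<\epsilon<1$. Outside a subfamily of mass at most $C(D,\epsilon)L$, each $Q$ admits an interval $I$ such that:*

- *$f(I)\subset B(x_Q,Dr_Q)$;*
- *$\operatorname{diam}f(I)\ge(2D-\epsilon)r_Q$;*
- *every point of $\Gamma\cap B(x_Q,Dr_Q)$ is within $\epsilon r_Q$ of $f(I)$.*

*Proof.* Enlarge each $X_k$ to a maximal $r_k$-separated set. Put $n=\lceil2D\rceil+4$. Apply Lemma 6 with $N=3n+10$ and with $m\ge10$ such that $30\cdot2^{-m}\le\epsilon$. Fix $k$, and let $B_k$ be the number of bad balls of that generation.

Partition $[0,1]$ into intervals whose images under $f$ have diameter at most $s$. Let $z_0,z_1,\dots$ be the images of the partition points, and let $w_i\in X_k$ be nearest to $z_i$. The walk $(w_i)$ visits every point of $X_k$. Its nontrivial steps are the edges of a connected graph $G$ on $X_k$, and they have length at most $3r$.

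*In a chart, an edge inside $B(x,(N-2)r)$ joins $\pi$-consecutive points of $X_k$.* Indeed, let the edge $ww'$ come from consecutive samples $z,z'$, and suppose $\pi(w)<\pi(v)<\pi(w')$ with $v\in X_k$. From $d(z,w)\le d(z,v)$ and (2.3) we get $\pi(z)\le\pi(v)-r/4$. Similarly $\pi(z')\ge\pi(v)+r/4$. This contradicts $|\pi(z)-\pi(z')|\le6s$.

Hence good vertices and their neighbours have degree at most two. Deleting the bad vertices therefore leaves at most $1+2B_k$ components, each a path or a cycle.

In a component, all but at most $2n$ vertices $x$ are midpoints of a simple path $P_x$ with $2n+1$ vertices. Call such an $x$ *crossed* if some stretch of the walk stays in $P_x$ and visits both of its ends.

Suppose $P_x$ and $P_{x'}$ are disjoint and lie in the same component. Take a simple path $W$ in the component that begins with $P_x$ and ends with $P_{x'}$. Start at a visit of the walk to the inner end of $P_x$. Follow the walk, forwards or backwards in time, until it first reaches an end of $W$. This happens in at least one time direction, because the walk visits every vertex. Until then the walk stays in $W$, by the degree bound. So $x$ or $x'$ is crossed.

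It follows that all but at most $6n+1$ vertices of each component are crossed. The exceptional balls have mass at most
$$\sum_k\big(B_k+(6n+1)(1+2B_k)\big)r_k\le CL .$$

Let $x$ be crossed. Then $P_x\subset B(x,3nr)$ and $\pi$ is monotone along $P_x$. At the two ends, $\pi$ has opposite signs and absolute value at least $(D+2)r$. So along the crossing stretch, $\pi(z_i)$ traverses $[-Dr,Dr]$ in steps of at most $6s$.

Choose a substretch on which $|\pi(z_i)|\le Dr-6s$ and whose extreme values are within $12s$ of $\pm Dr$. Let $I$ be its time interval. By (2.3), $f(I)\subset B(x,Dr)$ and $\operatorname{diam}f(I)\ge2Dr-29s$, and each point of $\Gamma\cap B(x,Dr)$ is within $22s$ of $f(I)$. ∎

**Lemma 8.** *In a normed space, let $y,y_1,y_2\in B(x,2R)$ lie within $a\le R/40$ of a line $\ell$. Suppose $|y_1-y_2|\ge R/10$ and that $y_1,y_2$ lie within $a'$ of a line $\ell'$. Then $d(y,\ell')\le163(a+a')$.*

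*Proof.* Let $z,z_1,z_2$ be nearest points on $\ell$ to $y,y_1,y_2$. Then $|z_1-z_2|\ge R/20$ and $|z-z_i|\le81R/20$. So $z$ is an affine combination of $z_1,z_2$ with coefficients of modulus at most $81$. Hence $d(z,\ell')\le162(a+a')$. ∎

**Proof of (1.1).** Discard the exceptional balls of Lemma 7 for $D=2\lambda A$ and $\epsilon=10^{-8}\epsilon_1$. Discard also the bad balls of Lemma 6 for $N=\lceil25A\rceil$ and $m=10$. The discarded mass is at most $C(A,\epsilon_1)L$.

For a remaining $Q=B(x,Ar)\in\mathscr B^\lambda$, put
$$R=\lambda Ar,\qquad w=4R\,b_\lambda(Q)\in(0,2R],\qquad\rho=\epsilon_1w/800 .$$
Since $50\epsilon_2w<\rho$, each $\xi\in S^*(\lambda Q)$ lies within $\rho$ of some line $\ell_\xi$.

The interval from Lemma 7 extends to an arc $\tau\in\Lambda(\lambda Q)$. This arc has diameter at least $3.9R$ and passes within $\epsilon r$ of every point of $\Gamma\cap B(x,2R)$. In particular it meets $B(x,r/3)$, so $\tau\in S^*(\lambda Q)$ by (ii).

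*Step 1: many points lie away from $\tau$.* By (iii), some $\xi\in S^*(\lambda Q)$ has a point at distance more than $800\rho$ from $\ell_\tau$. Apply Lemma 8 with $\ell=\ell_\xi$, $\ell'=\ell_\tau$, $a=\rho$ and $a'=2\rho$. It shows that
$$\operatorname{diam}\{y\in\xi:d(y,\ell_\tau)\le2\rho\}\le R/10 .$$
The arc $\xi$ meets $B(x,R)$ and, by (i), reaches the boundary of $B(x,2R)$. So there is an open interval $U\subset[R,3R/2]$ of length $R/5$ such that for each $u\in U$ some $y\in\xi$ satisfies
$$|y-x|=u,\qquad d(y,\tau)\ge\rho.\tag{4.1}$$
In particular $\rho\le\epsilon r$, and hence $w\le10^{-5}R$.

*Step 2: each such $y$ belongs to a fork of size comparable to $w$.* All arcs of $\Lambda(\lambda Q)$ lie within $2w$ of one line. Apply Lemma 8 to that line and $\ell_\tau$, with $y_1,y_2\in\tau$ far apart. It gives $d(y,\ell_\tau)\le500w$.

Let $\varphi$ be a norm-one functional that norms the direction of $\ell_\tau$. Any two points $z,z'$ within $500w$ of $\ell_\tau$ satisfy
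$$|z-z'|\le|\varphi(z-z')|+2000w .$$
So $\varphi(\tau-x)$ is a subinterval of $[-2R,2R]$ of length at least $3.8R$, and it contains $[-1.8R,1.8R]$. As $|\varphi(y-x)|\le1.5R$, there is a subarc $K$ of $\tau$ with
$$\varphi(K-y)=[-2001w,2001w].$$
Then $\operatorname{diam}K\ge4002w$, and $\rho\le|y-z|\le4001w$ for $z\in K$. Thus $(K,y)$ is a $\rho$-fork in $B(y,4001w)$.

*Step 3: counting.* Choose $j\in\mathbb Z$ with $2^{-j}\le4\lambda At<2^{1-j}$. Let $n_k$ be the number of remaining balls of $\mathscr B^\lambda$ of generation $k$ with $t\le b_\lambda(Q)<2t$. For these balls, $r_{k+j}\le w<4r_{k+j}$.

By (C1), we can choose at least $n_k/(5N)$ of them with $5R$-separated centres. For each chosen ball, take at least $R/(5r_{k+j})$ points as in (4.1), using $r_{k+j}$-separated values of $u$. Together these points form an $r_{k+j}$-separated set $Y_{k+j}$ with
$$n_kr_k\le25N\,r_{k+j}\,\#Y_{k+j}.$$
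By Step 2, Lemma 5 applies to the sets $Y_{k+j}$ with constant $\max(16004,800/\epsilon_1)$, which does not depend on $t$. Hence $\sum_kn_kr_k\le CL$. This proves (1.1).

Summing (1.1) over dyadic $t$, and using $\beta_\Gamma(Q)\le\min(1,10b_\lambda(Q))$, gives (1.2).

**Sharpness.** Let $\Gamma$ be the boundary of $[0,1]\times[0,h]$, where $h=4A2^{-n}$ and $n$ is large. Let $f$ go once around $\Gamma$, starting at a corner. Take any multiresolution family.

If $h\le r_k\le1/(100A)$, then at least $c/r_k$ centres have abscissa in $[1/4,3/4]$, with $c>0$ absolute. For these balls, $\Lambda(Q)$ consists of two parallel segments. So $Q\in\mathscr B^1$ and $\beta_\Gamma(Q)=h/(4Ar_k)=2^{k-n}$.

The left side of (1.2) is therefore at least $c\sum_{j=j_0}^{n-j_0}\phi(2^{-j})$, where $j_0=j_0(A)$, while $\mathcal H^1(\Gamma)\le4$. Let $n\to\infty$. ∎

## 5. Proof of Theorem 3

Let $\Sigma$ denote the right side in Theorem 3.

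### 5.1. The bound $\mathcal L(E)\le C\Sigma$

Assume $\Sigma<\infty$. Call $y\in X_k$ *flat* (in generation $k$) if $\kappa_E(B(y,Ar_k))\le1/4$. If $n_k$ is the number of non-flat points, then $\sum n_kr_k\le4^q\Sigma$.

Fix $k$ and put $r=r_k$. A *tripod* $(z;u_1,u_2,u_3)$ consists of four distinct points of $X_k$ with $\partial_1(u_i,z,u_j)\le r/2$ for $i\ne j$. For every ordering of the $u_i$,
$$\partial_1(u_i,u_j,u_l)\ge2d(u_j,z)-r\ge r .$$
So the ball of a flat point contains no tripod.

Give each *new* point $y\in X_k\setminus X_{k-1}$ a parent $z\in X_{k-1}$ with $r\le d(y,z)<2r$.

*A parent has at most four flat children.* Otherwise three flat children have distances to $z$ that differ by less than $r/2$. For any two of them, $\partial_1(z,y,y')$ and $\partial_1(z,y',y)$ exceed $r/2$. Flatness then forces $\partial_1(y,z,y')\le r/4$, which produces a tripod.

By induction, every $X_k$ is finite. Let $\mathsf T_k$ be a minimum spanning tree on $X_k$, with length $M_k$. We use three standard consequences of edge exchange:

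- Edges of $\mathsf T_k$ join adjacent points.
- If $za$ and $zb$ are edges, then $ab$ is a longest side of $\{a,z,b\}$.
- After deleting the edges longer than $t$, two points are connected if and only if they are joined in $X_k$ by a chain with steps at most $t$.

Let $\mathsf F$ be the forest obtained from $\mathsf T_{k-1}$ by deleting its edges longer than $68r$. Let $c_k$ be the number of deleted edges.

If $z$ has degree at least three in $\mathsf F$, then $z$ and all its neighbours in $\mathsf F$ are non-flat. Otherwise $z$ and three neighbours would form a tripod in the ball of a flat point, since $A\ge136$. The edges at such vertices thus form a forest on at most $n_k$ vertices. So the degrees of such vertices sum to at most $2n_k$. Counting leaves, $\mathsf F$ has at most $2(c_k+1)+2n_k$ vertices of degree at most one.

We now extend $\mathsf T_{k-1}$ to a spanning tree on $X_k$. Join a new point directly to its parent if it is non-flat, or if its parent has degree at most one in $\mathsf F$. This costs at most
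$$18n_kr+16(c_k+1)r .$$

Any other new point $y$ is flat, and its parent $z$ has two edges $za,zb$ in $\mathsf F$. We claim that $y$ lies in the lens of one of them. We have $d(y,z)<2r\le\min(d(z,a),d(z,b))$. If $y$ were in neither lens, then $ya$ and $yb$ would be longest sides of $\{y,z,a\}$ and $\{y,z,b\}$. Then $(z;y,a,b)$ would be a tripod. Assign $y$ to one of these edges whose lens contains it. Each edge receives at most eight points.

Consider an edge $za$ that receives $y_1,\dots,y_j$, where $j\ge1$. Name its ends so that $z$ has another edge $zb$ in $\mathsf F$. Order the $y_i$ by increasing distance from $z$, and put $y_{j+1}=a$. All these points lie in the ball $Q=B(y_1,Ar)$ of the flat point $y_1$. For each $i$,
$$\partial_1(b,z,y_i)\le\partial_1(b,z,a)+\partial_1(z,y_i,a)\le r/2 .$$
So $y_iy_{i+1}$ is not a longest side of $\{z,y_i,y_{i+1}\}$, because otherwise $(z;b,y_i,y_{i+1})$ would be a tripod. Hence $zy_{i+1}$ is a longest side, and $\partial_1(z,y_i,y_{i+1})\le\nu(Q)r$. Replacing $za$ by the path $z,y_1,\dots,y_j,a$ costs
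$$\sum_{i=1}^j\partial_1(z,y_i,y_{i+1})\le8\nu(Q)r .$$
Different edges use different balls $Q$. Therefore
$$M_k-M_{k-1}\le8\sum_{r_Q=r_k}\nu(Q)r_k+18n_kr_k+16(c_k+1)r_k.\tag{5.1}$$

Let $l\ge k$. A chain in $X_l$ with steps at most $64r_k$ projects, by nearest points, to a chain in $X_{k-1}$ with steps at most $68r_k$. So $c_k$ is at most the number of edges of $\mathsf T_l$ longer than $64r_k$. This gives $\sum_{k\le l}c_kr_k\le M_l/32$.

Sum (5.1) over the $k\le l$ with $r_k\le\operatorname{diam}E$; the earlier nets are single points. We get $M_l\le C\Sigma+M_l/2$, so $M_l\le2C\Sigma$ for all $l$.

Traversing $\mathsf T_l$ twice along segments gives a $4C\Sigma$-Lipschitz path on $[0,1]$ through $X_l$. These paths lie in the closed convex hull of $E$, which is compact because $E$ is totally bounded. By Arzelà–Ascoli a subsequence converges, and the image of the limit contains $E$.

### 5.2. The bound $\Sigma\le C\mathcal L(E)$

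Let $\Gamma\supset E$ be a rectifiable curve. Clearly $\operatorname{diam}E\le L$, and Theorem 2 bounds $\sum\kappa_E(Q)^qr_Q$. It remains to bound $\sum\nu(Q)r_Q$. Apply Lemma 6 with $N=\lceil10A\rceil$ and $m=10$.

A *link* of generation $k$ is an adjacent pair $e\subset X_k$, of length $|e|\le Ar_k$, at least one of whose ends is the centre of a good ball of generation $k$. By (C3), in that ball's chart $e$ is a consecutive pair of $X_k$. Its cell consists of the points of $X_{k+1}$ lying weakly between its ends.

Call the consecutive pairs of the cell the *pieces* of $e$. By (C3), they are adjacent in $X_{k+1}$ and do not depend on the chart. A link has at most $C$ pieces, each of length at most $Ar_k$. Put
$$\gamma(e)=\sum_{\text{pieces }e'}|e'|-|e| .$$
By the triangle inequality, $\gamma(e)\ge0$ and $\partial(T)\le\gamma(e)$ for every triple $T$ in the cell.

If the cells of two links of the same generation meet, both cells lie in one chart. Hence distinct links of a generation have no common piece, and each point of $X_{k+1}$ is an end of at most two of their pieces. There are at most $2\#X_k$ links of generation $k$.

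We claim that
$$\sum_e\gamma(e)\le CL.\tag{5.2}$$
In the sum over generations $k\le l$, every piece that is itself a link of generation at most $l$ cancels. The remaining pieces are of three kinds.

1. *Pieces of links of generation $l$.* Their total length is at most $Cr_l\#X_l\le CL$, by (2.1).

2. *Pieces whose ends are centres of bad balls of generation $k+1$.* Their total length is at most $C$ times the bad mass.

3. *Pieces of length greater than $Ar_{k+1}\ge70r_k$.* For such a piece, use (C2) to choose $z\in\Gamma$ with $\pi(z)$ within $4s$ of the midpoint of the coordinates of its ends. Then $30r_k\le d(z,X_{k+1})\le Ar_k$. So $r_k\le d(\cdot,E)\le2Ar_k$ on $\Gamma\cap B(z,r_k)$, a set of $\mathcal H^1$-measure at least $r_k$. A point belongs to such sets in boundedly many generations. By (C1), it belongs to boundedly many in each generation. So these pieces also have total length at most $CL$.

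This proves (5.2).

The bad balls contribute at most $CL$ to $\sum\nu(Q)r_Q$. Let $Q$ be good, of generation $k+1$, with $\nu(Q)>0$. Let $e\subset X_k\cap Q$ be an adjacent pair realizing $\nu(Q)$; then $|e|\le Ar_k$. If $e$ is a link, then $\nu(Q)r_Q\le\gamma(e)$. Otherwise the ends of $e$ are centres of bad balls of generation $k$, and we charge $\nu(Q)r_Q\le Ar_k$ to one of them. By (C1), each link and each bad ball is charged at most $5N$ times. Thus $\sum\nu(Q)r_Q\le CL$. ∎

## 6. Proof of Theorem 4

### 6.1. Geometry of the norm

For unit vectors $u,v\in L_p(\mu)$ we have $1-J_u(v)=\int\Psi(u,v)\,d\mu$, where
$$\Psi(a,b)=\tfrac1p|b|^p+\big(1-\tfrac1p\big)|a|^p-|a|^{p-1}\operatorname{sgn}(a)\,b .$$
The function $\Psi$ is continuous, $p$-homogeneous and positive off the diagonal. By Taylor's formula, $\Psi(a,b)/\Psi(b,a)\to1$ as $(a,b)$ approaches a nonzero point of the diagonal. Compactness of the unit circle gives $\Psi(a,b)\le\Theta(p)\Psi(b,a)$, which proves (1.3).

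Now assume (1.3). For $u\ne0$ put $F_u(v)=|v|-J_u(v)$, which is nonnegative and sublinear in $v$. For $v\neq0$ put $D(u,v)=F_u(v)/|v|$. This depends only on the directions of $u$ and $v$, and $D(u,v)\le\Theta D(v,u)$. We claim that
$$F_u(u+v)\le(|v|/|u|)^{1/\Theta}F_u(v),\tag{6.1}$$
$$D(u,w)\le C(\Theta)\big(D(u,v)+D(v,w)\big).\tag{6.2}$$
The argument is familiar from the engulfing property of convex functions; compare [FM].

For unit vectors $u,w$, put $z_t=(1-t)u+tw$ and $\psi(t)=F_u(z_t)$. If $w\ne-u$, then, using $|z_t|\le1$,
$$t\psi'(t)=(J_{z_t}-J_u)(z_t-u)=\psi(t)+D(z_t,u)\ge(1+1/\Theta)\psi(t).$$
Hence $\psi(t)\le t^{1+1/\Theta}\psi(1)$ on $[0,1]$. This also holds for $w=-u$, where $\psi(t)=2(2t-1)_+\le2t^2$.

Applying this to the directions of $u$ and $v$, with $t=|v|/(|u|+|v|)$, gives (6.1). Taking $t=1/2$ gives
$$(1-2^{-1/\Theta})D(u,w)\le\psi(1)-2\psi(\tfrac12)=2-|u+w|\le D(v,u)+D(v,w),$$
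and (6.2) follows.

### 6.2. The estimate

Since $\nu+\kappa_E^2\le(1+2A)\kappa_E$, Theorem 3 gives the upper bound on $\mathcal L(E)$.

For the converse, let $\Gamma\supset E$ be a rectifiable curve. Enlarge each $X_k$ to a maximal $r_k$-separated subset of $\Gamma$; nestedness is no longer needed. It suffices to bound $\sum W(Q)$, where $W(Q)=\kappa_\Gamma(Q)r_Q$. Apply Lemma 6 with $N=\lceil4A\rceil$ and with $m\ge10$ to be chosen. Below, $C$ depends on $A$ and $\Theta$ but not on $m$.

Let $Q$ be good, of generation $k$. Let $W^*$ be the maximum of $W(Q')$ over the balls $Q'$ of generation $k+m$ centred in $2Q$. We claim that
$$W(Q)\le C\eta_Q+C2^{-m/\Theta}W^*.\tag{6.3}$$

Put $\eta=\eta_Q$ and $u=p_n-p_0$. Since $\sum_iF_u(p_i-p_{i-1})=\eta$, sublinearity gives
$$F_u(p_j-p_i)\le\eta\qquad(i\le j).\tag{6.4}$$

For $y\in\Gamma\cap Q$, choose vertices $y^\pm$ with coordinates within $s$ of $\pi(y)\pm10s$. Then $6s\le|y^\pm-y|\le13s$, and $e=y^+-y^-$ has norm at least $17s$. So $\{y^-,y,y^+\}$ is $s$-separated, has longest side $y^-y^+$, and lies in one of the balls $Q'$. Thus
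$$F_e(y-y^-)+F_e(y^+-y)=\partial\{y^-,y,y^+\}\le W^* .$$
Also $D(u,e)\le\eta/s$ by (6.4). So (6.2) gives
$$D(u,y-y^-)+D(u,y^+-y)\le C(\eta+W^*)/s.\tag{6.5}$$

Now let $y,z\in\Gamma\cap Q$ satisfy $|y-z|\ge r$ and $\pi(y)<\pi(z)$. Write $z-y=w+v_1+v_2$, where
$$w=z^--y^+,\qquad v_1=y^+-y,\qquad v_2=z-z^- .$$
Then $|w|\ge r/2$, and $D(u,w)\le2\eta/r$ by (6.4). By (1.3), (6.2) and (6.5),
$$F_w(v_1+v_2)\le C(\eta+W^*).$$
Since $|v_1+v_2|\le26s$, inequality (6.1) gives $F_w(z-y)\le C2^{-m/\Theta}(\eta+W^*)$. One more use of (6.2) yields
$$F_u(z-y)\le C\eta+C2^{-m/\Theta}W^* .$$
An $r$-separated triple in $\Gamma\cap Q$, ordered by $\pi$, satisfies
$$\partial\{y_1,y_2,y_3\}\le F_u(y_2-y_1)+F_u(y_3-y_2).$$
This proves (6.3).

Let $\Sigma_l$ be the sum of $W(Q)$ over generations $k\le l$. It is finite, and $\Sigma_{l+m}\le\Sigma_l+6AmL$ by (2.1). By (C1), each $Q'$ is used in (6.3) by at most $5N$ good balls. Summing (6.3) and adding the bad balls gives
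$$\Sigma_l\le C(A,\Theta,m)L+C2^{-m/\Theta}\,\Sigma_l .$$
Choose $m$ so that $C2^{-m/\Theta}\le1/2$, absorb the last term, and let $l\to\infty$. ∎
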